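\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{con*}{Uniformity Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\bmu}{\boldsymbol{\mu}}
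\newcommand{\nl}{\triangleleft}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}

\keywords{Subgroup growth, free nilpotent groups, uniformity of Euler
  factors, point configurations, reduced zeta functions}
\subjclass[2020]{11M41, 20E07, 20F18, 17B01, 14G15}

\begin{document}
\title[Free nilpotent groups and point configurations]{Zeta functions of
  free nilpotent groups and point configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We study the Dirichlet series counting the subgroups, resp.\ the normal
  subgroups, of finite index in a free nilpotent group. Grunewald, Segal,
  and Smith conjectured in 1988 that almost all Euler factors of such a
  series are given by a single rational function in $p$ and $p^{-s}$. We
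  disprove this conjecture, for both series, in every nilpotency class
  $c\geq 3$: once the number of generators is large, not even finitely many
  rational functions suffice.

  We deduce this from a universality theorem. Modulo a suitable prime $\ell$,
  and for $p$ in a suitable residue class, the coefficients of these series
  span the point counts of all schemes of finite type over $\Z$. For normal
  subgroups in class four we show that the conjecture fails for every number
  of generators $d\geq5$, at index~$p^{21}$.
\end{abstract}
\maketitle

\section{Introduction and main results}
Let $G$ be a finitely generated nilpotent group. For $n\in\N$, write
$a_n^{\leq}(G)$ for the number of subgroups and $a_n^{\nl}(G)$ for the number
of normal subgroups of index $n$ in~$G$. For $*\in\{\leq,\nl\}$ the associated
\emph{zeta function} is
$$\zeta^*_G(s)=\sum_{n=1}^\infty a^*_n(G)n^{-s}
=\prod_{p\textup{ prime}}\zeta^*_{G,p}(s),\qquad
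\zeta^*_{G,p}(s)=\sum_{n=0}^\infty a^*_{p^n}(G)p^{-ns}.$$
Each Euler factor is a rational function in $p^{-s}$; see~\cite{GSS}. The zeta
function is \emph{finitely uniform} if there are $W_1,\dots,W_r\in\Q(X,Y)$
such that, for almost all primes~$p$, the factor $\zeta^*_{G,p}(s)$ is one of
the $W_i(p,p^{-s})$. It is \emph{uniform} if one may take $r=1$. The basic
example is
\begin{equation}\label{equ:abelian}
\zeta^*_{\Z^d,p}(s)=\prod_{i=0}^{d-1}\frac1{1-p^{i-s}}.
\end{equation}

Uniformity makes an Euler product accessible to combinatorics. Starting
from~\eqref{equ:abelian}, Carnevale and Voll~\cite{CV} found uniform formulae
for the orbit Dirichlet series of products of maps modelled on the groups
$\Z^d$, and used them to study functional equations and natural boundaries. The
general theory of natural boundaries in \cite[Chapter~5]{duSW} also takes a
uniform Euler product as its input. It has long been expected that uniformity
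persists when $\Z^d$ is replaced by the free nilpotent group $F_{c,d}$ of class
$c$ on $d$ generators.

\begin{con*}[Grunewald, Segal, and Smith {\cite[p.~188]{GSS}}]
For all $c,d\in\N$, the zeta functions $\zeta^{\leq}_{F_{c,d}}(s)$ and
$\zeta^{\nl}_{F_{c,d}}(s)$ are uniform.
\end{con*}

Our first main result refutes both halves of the conjecture, as well as their
weakenings to finite uniformity.

\begin{thm}\label{thm:main}
Let $c\geq3$ and $*\in\{\leq,\nl\}$. For all but finitely many $d\in\N$, the
zeta function $\zeta^*_{F_{c,d}}(s)$ is not finitely uniform.
\end{thm}

The bound on the class cannot be lowered, as $\zeta^{\nl}_{F_{2,d}}(s)$ is
uniform for all $d$; see \cite[Theorem~2]{GSS}. Theorem~\ref{thm:main} rests on
the fact that, from class three onwards, the subgroups of free nilpotent groups
detect every system of polynomial equations.

\begin{thm}\label{thm:univ}
Let $c\geq3$, $*\in\{\leq,\nl\}$, and let $e>c$ be a prime. Let
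$\ell\equiv1\pmod e$ be a prime which is sufficiently large in terms of $c$ and
$e$, and let $\eta\in\F_\ell^\times$ have order~$e$. For every scheme $\cX$ of
finite type over $\Z$ there are finitely many triples
$(b_i,d_i,n_i)\in\Z\times\N\times\N_0$ such that
$$|\cX(\F_p)|\equiv\sum_i b_i\,a^*_{p^{n_i}}(F_{c,d_i})\pmod\ell$$
for almost all primes $p\equiv\eta\pmod\ell$.
\end{thm}

By a theorem of du Sautoy and Grunewald \cite[Theorem~1.3 and
Section~5]{duSG}, for each $G$ and $*$ there are varieties $\cV_1,\dots,\cV_r$
over $\Q$ and $W_1,\dots,W_r\in\Q(X,Y)$ with
\begin{equation}\label{equ:denef}
\zeta^*_{G,p}(s)=\sum_{i=1}^r|\cV_i(\F_p)|\,W_i(p,p^{-s})
\quad\textup{for almost all }p.
\end{equation}
The conjecture says that for free nilpotent groups a single point will do. In
fact no finite list of varieties does.

\begin{cor}\label{cor:list}
Let $c\geq3$, $*\in\{\leq,\nl\}$, and let $\cV_1,\dots,\cV_r$ be varieties
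over~$\Q$. There are only finitely many $d$ for which $G=F_{c,d}$ admits a
formula~\eqref{equ:denef} with these varieties.
\end{cor}

The proof of Theorem~\ref{thm:univ} has two steps. In
Section~\ref{sec:invariant} we count subgroups modulo $\ell$ through the fixed
points of a product of iterated wreath products of very different sizes. This
separates the single parameter $n$ into arbitrarily many parameters, and so
prevents cancellation between unrelated families of subgroups. In
Section~\ref{sec:graphs} we choose these parameters so that the fixed points
describe configurations of points and lines in a projective plane.
Theorems~\ref{thm:main} and~\ref{thm:univ} and Corollary~\ref{cor:list} are
proved in Section~\ref{sec:proofs}.

We do not determine the exceptional values of $d$ in Theorem~\ref{thm:main};
in particular, we do not decide the case $d=2$. In Section~\ref{sec:four} we
obtain explicit counterexamples by an independent argument.

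\begin{thm}\label{thm:four}
Let $d\geq5$. There is no $f\in\Q(X)$ such that
$a^{\nl}_{p^{21}}(F_{4,d})=f(p)$ for almost all primes $p$. In particular,
$\zeta^{\nl}_{F_{4,d}}(s)$ is not uniform.
\end{thm}

The evidence for the conjecture includes the explicit formulae for
$\zeta^\nl_{F_{2,d}}(s)$ in~\cite{Voll}, their extension to number rings
in~\cite{CSV}, and Woodward's computations for $F_{3,2}$; see
\cite[Chapter~2]{duSW}. The first nilpotent group whose zeta functions are not
finitely uniform is due to du Sautoy~\cite{duS}, who built an elliptic curve
into its presentation. The earlier work closest to ours concerns a related
counting problem: du Sautoy and Lee~\cite{duSL} found that the numbers of graded
ideals in the free nilpotent $\F_p$-Lie algebra of class six on two generators
are not all polynomial in~$p$. Encoding equations by point configurations goes
back to von Staudt. It underlies Mn\"ev's universality theorem~\cite{Mnev} and
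the disproof of Kontsevich's polynomiality conjecture by Belkale and
Brosnan~\cite{BB}. A universality theorem in the form of a congruence, for
orbits of unipotent groups, is due to Rossmann~\cite{Rossmann}. Fixed points of
tori were used in the present subject by Evseev~\cite{Evseev}.

\subsection{Notation}
We put $\N=\{1,2,\dots\}$, $\N_0=\N\cup\{0\}$, and $[m]=\{1,\dots,m\}$.
``Almost all'' means all but finitely many. The length of a module is denoted by
$\len$, and the terms of a lower central series by $\gamma_i$. Congruences
without a stated modulus are modulo~$\ell$. We often use that a finite set on
which an $\ell$-group acts has, modulo $\ell$, as many elements as fixed points.
If $q\equiv1$, then the number of subspaces of codimension $k$ in $\F_q^g$ is
congruent to $\binom gk$.

\section{Invariant subalgebras and ideals}\label{sec:invariant}
Let $\ff_{c,d}$ be the free nilpotent Lie ring of class $c$ on $d$ generators.
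Write $a^*_{p^n}(\ff_{c,d})$ for the number of subalgebras (if $*$ is $\leq$),
resp.\ ideals (if $*$ is $\nl$), of index $p^n$ in $\ff_{c,d}\otimes\Z_p$. By
\cite[Theorem~4.1]{GSS}, given $c$ and $d$,
\begin{equation}\label{equ:lie}
a^*_{p^n}(F_{c,d})=a^*_{p^n}(\ff_{c,d})\quad\textup{for almost all $p$ and all $n$.}
\end{equation}
Until the end of Section~\ref{sec:proofs} we fix $c,*,e,\ell,\eta$ as in
Theorem~\ref{thm:univ}. Let $\cP$ be the set of primes $p\equiv\eta$, and let
$\cA$ be the $\F_\ell$-vector space spanned by the functions
$$\cP\to\F_\ell,\qquad p\mapsto a^*_{p^n}(\ff_{c,d})\qquad(d\in\N,\ n\in\N_0).$$
A \emph{constant} is an element of $\F_\ell$ which does not depend on $p\in\cP$.

\subsection{Weights}
As $\ell$ is large, the sums
\begin{equation}\label{equ:distinct}
\sum_{j=0}^{e-1}n_j\eta^j\in\F_\ell,\qquad n_j\in\N_0,\quad\sum_j n_j\leq c,
\end{equation}
are pairwise distinct. Indeed, since $e>c$, the difference of two distinct
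polynomials $\sum n_jX^j$ of this kind is not divisible by
$1+X+\dots+X^{e-1}$. Its resultant with the latter polynomial is thus a nonzero
integer, bounded in terms of $c$ and $e$.

Let $p\in\cP$ and $q=p^e$, so that $q\equiv1$. The ring $\fo=\Z_p[\mu_\ell]$ is
unramified of degree $e$ over $\Z_p$, with residue field $\F_q$ and Frobenius
automorphism $\sigma$. Given a finite set~$\Omega$, put $d=3+e|\Omega|$ and
regard $\ff_{c,d}\otimes\Z_p$ as the free nilpotent $\Z_p$-Lie algebra on the
module $\Z_p^3\oplus\fo^\Omega$. The group $\mu_\ell^\Omega\rtimes\Sym(\Omega)$
acts on it, fixing $\Z_p^3$ pointwise.

We extend scalars to $\fo$ and use the primitive idempotents of
$\fo\otimes_{\Z_p}\fo\cong\fo^e$. The resulting algebra $L$ is the free
nilpotent $\fo$-Lie algebra of class $c$ on a basis of $V=\fo^3$ and the
\emph{letters} $x_{\omega,j}$, where $\omega\in\Omega$ and $j\in\Z/e$. Here
$\sigma$ acts semilinearly, with $\sigma x_{\omega,j}=x_{\omega,j+1}$, and
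$(\xi_\omega)\in\mu_\ell^\Omega$ multiplies $x_{\omega,j}$ by
$\xi_\omega^{\eta^j}$.

The \emph{degree} of a Lie monomial is its length. Its \emph{weight} is the
formal sum $\alpha$ of the letters in it; elements of $V$ have weight zero. We
write $|\alpha|\leq c$ for the number of these letters, so that
$L=\bigoplus_\alpha L_\alpha$. By \eqref{equ:distinct}, distinct weights afford
distinct characters of $\mu_\ell^\Omega$. By Galois descent, the
$\mu_\ell^\Omega$-invariant submodules of index $p^n$ in
$\ff_{c,d}\otimes\Z_p$ therefore correspond to the $\sigma$-invariant
$\fo$-submodules $H=\bigoplus_\alpha H_\alpha$ of $L$ with $\len(L/H)=n$. Such
an $H$ is a subalgebra, resp.\ an ideal, if and only if
\begin{equation}\label{equ:incl}
[H_\alpha,H_\beta]\subseteq H_{\alpha+\beta},\quad\textup{resp.}\quad
[L_\alpha,H_\beta]\subseteq H_{\alpha+\beta},
\end{equation}
for all $\alpha,\beta$. Call $\alpha$ \emph{active} if $H_\alpha\neq L_\alpha$.
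The condition \eqref{equ:incl} is void unless $\alpha+\beta$ is active.

\subsection{Blocks and costs}
For $k\in\N$, let $P_k$ be the $k$-fold iterated wreath product of the cyclic
group $C_\ell$, acting transitively on $\ell^k$ points. Given
$\bk=(k_1,\dots,k_m)\in\N^m$, let $\Omega$ be the disjoint union of
\emph{blocks} $\Omega_1,\dots,\Omega_m$ with $|\Omega_i|=\ell^{k_i}$, and set
$$P_\bk=P_{k_1}\times\dots\times P_{k_m},\qquad
\Gamma=P_\bk\times\langle\sigma\rangle.$$
We call $H=\bigoplus H_\alpha$ \emph{admissible} if it has finite colength, is
$\Gamma$-invariant, and satisfies~\eqref{equ:incl}. The \emph{support}
$\supp\alpha\subseteq[m]$ of a weight records the blocks which occur in it.

An element of $P_\bk$ which fixes $\alpha$ permutes the at most $c<\ell$ points
of $\Omega$ occurring in $\alpha$, so it fixes each of them. As $e>c$, no nonzero
weight is fixed by $\sigma$. The orders of $P_\bk$ and $\sigma$ are coprime.
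Hence the stabilizer in $\Gamma$ of a nonzero weight is the pointwise stabilizer
in $P_\bk$ of the points occurring in it. For $S\subseteq[m]$, put
$k_S=\sum_{i\in S}k_i$, and let $\varepsilon_S=e$ if $S\neq\varnothing$ and
$\varepsilon_\varnothing=1$. The size of the $\Gamma$-orbit of a weight with
support $S$ is then divisible by $\varepsilon_S\ell^{k_S}$. We may thus define
the \emph{cost} $\bn=(n_S)_{S\subseteq[m]}$ of an admissible $H$ by
$$n_S=\frac1{\varepsilon_S\ell^{k_S}}\sum_{\supp\alpha=S}
\len(L_\alpha/H_\alpha)\in\N_0.$$
Let $z_\bk(\bn)$ be the number of admissible $H$ of cost $\bn$, viewed as a
function of $p\in\cP$. Counting the fixed points of the $\ell$-group
$\mu_\ell^\Omega\rtimes P_\bk$ gives
\begin{equation}\label{equ:fixed}
a^*_{p^n}(\ff_{c,d})\equiv\sum_{\bn}z_\bk(\bn),\quad
\textup{summed over the $\bn$ with }\sum_S\varepsilon_S\ell^{k_S}n_S=n.
\end{equation}

\begin{lem}\label{lem:stable}
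Let $i\in[m]$ and assume that $n_S<\ell^{k_i}$ whenever $i\in S$. Then
$z_\bk(\bn)$ does not change when $k_i$ is replaced by $k_i+1$.
\end{lem}

\begin{proof}
The enlarged block consists of $\ell$ copies of $\Omega_i$, and
$P_{k_i+1}=P_{k_i}^\ell\rtimes C_\ell$. An ordered pair of points in different
copies has an orbit of size $\ell^{2k_i+1}$. An active weight of support $S$
which meets two copies would therefore contribute at least
$\ell^{2k_i+1}/\ell^{k_i+1}=\ell^{k_i}$ to $n_S$. So an admissible $H'$ of cost
$\bn$ for the enlarged set has no such active weight. It is thus determined by
its restriction $H$ to the weights which avoid all copies but the first. This
restriction is admissible for $\bk$ and has cost $\bn$.

Conversely, given $H$, transport it to the other copies by $C_\ell$, and let all
weights meeting two copies be inactive. The result is invariant, as each factor
$P_{k_i}$ acts trivially on the spaces $L_\alpha$ for which $\alpha$ avoids the
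corresponding copy. Each inclusion \eqref{equ:incl} is either void or involves at
most one copy, in which case it holds because it holds for $H$.
\end{proof}

\subsection{Separating the variables}
We now recover individual terms from the sums~\eqref{equ:fixed}.

\begin{pro}\label{pro:separate}
If $n_S<\ell$ for all $S\subseteq[m]$, then $z_{(1,\dots,1)}(\bn)\in\cA$.
\end{pro}

\begin{proof}
By Lemma~\ref{lem:stable} we may allow entries $k_i=\infty$ in $z_\bk(\bn)$,
standing for any sufficiently large value. Let $0\leq j\leq m$ and
$\bk\in\N^j$. For a family $\bnu=(\nu_J)$ of nonnegative integers indexed by the
subsets $J\subseteq[m]\setminus[j]$, put
$$y_\bk(\bnu)=\sum_\bn z_{(\bk,\infty,\dots,\infty)}(\bn),$$
the sum extending over the finitely many $\bn$ such that
$$\sum_{S\subseteq[j]}\varepsilon_{S\cup J}\,\ell^{k_S}\,n_{S\cup J}=\nu_J
\quad\textup{for all }J.$$
We show by downward induction on $j$ that $y_\bk(\bnu)\in\cA$ for all $\bk$ and
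$\bnu$. For $j=m$ this is \eqref{equ:fixed}. For $j=0$ it says that all
$z_{(\infty,\dots,\infty)}(\bn)$ lie in $\cA$, which implies the proposition by
Lemma~\ref{lem:stable}.

Assume the claim for $j\geq1$, and let $\bk\in\N^{j-1}$. Write an argument of
$y_\bk$ as a pair $(\bnu^0,\bnu^1)$, where $\nu^0_J=\nu_J$ and
$\nu^1_J=\nu_{J\cup\{j\}}$ for $J\subseteq[m]\setminus[j]$. Choose $k\in\N$ such
that $\ell^k$ exceeds all entries of $\bnu^0$ and $\bnu^1$. Then
\begin{equation}\label{equ:carry}
y_{(\bk,k)}(\bnu^0+\ell^k\bnu^1)=\sum_{\mathbf 0\leq\bmu\leq\bnu^1}
y_\bk\bigl(\bnu^0+\ell^k(\bnu^1-\bmu),\,\bmu\bigr).
\end{equation}
To see this, sort the $\bn$ contributing to the left-hand side by the values
$$\mu_J=\sum_{S\subseteq[j-1]}e\,\ell^{k_S}\,n_{S\cup\{j\}\cup J}.$$
As $\nu_J^0<\ell^k$, we have $\mu_J\leq\nu^1_J<\ell^k$. In particular
$n_S<\ell^k$ whenever $j\in S$, and Lemma~\ref{lem:stable} allows us to replace
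$k$ by $\infty$. This proves \eqref{equ:carry}.

The left-hand side of \eqref{equ:carry} lies in $\cA$, and the term
$\bmu=\bnu^1$ on the right is $y_\bk(\bnu^0,\bnu^1)$. Induction on
$\sum_J\nu^1_J$, for all $\bnu^0$ at once, shows that this term lies in~$\cA$.
\end{proof}

\section{Sums over graphs}\label{sec:graphs}
From now on all $k_i$ are equal to $1$. Each block then carries $N=e\ell$
letters, permuted simply transitively by $C_\ell\times\langle\sigma\rangle$. We
identify each block with $\Z/\ell$ and write $x_i$ for the letter $x_{0,0}$ of
the $i$-th block. We only use costs with $n_S=0$ for $|S|\geq3$, and with
$$n_\varnothing=0\ \textup{ for subalgebras},\qquad
n_\varnothing=3\ \textup{ for ideals}.$$
In both cases $[V,H]\subseteq H$.

\subsection{States}
Fix the weight-zero component $H_0$. A \emph{state} of cost $s$ is an admissible
$A$ for a single block, with this weight-zero component and with $n_{\{1\}}=s$.
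Given states $A$ and $B$, let $w_n(A,B)$ be the number of admissible $H$ for two
blocks which restrict to $A$ and $B$ and have $n_{\{1,2\}}=n$. Note that $w_0=1$.
As each inclusion \eqref{equ:incl} only involves weights supported within
$\supp(\alpha+\beta)$,
\begin{equation}\label{equ:graph}
z_{(1,\dots,1)}(\bn)=\sum_{H_0}\ \sum_{A_1,\dots,A_m}\ \prod_{i<j}
w_{n_{\{i,j\}}}(A_i,A_j),
\end{equation}
where $A_i$ runs through the states of cost $n_{\{i\}}$.

Let $R=\bigoplus_k R_k$ be the tensor algebra of $V$. It acts on $L$ through the
adjoint action of $V$. Let $\iota$ be the anti-automorphism of $R$ which is $-1$
on $V$, and put $\fm=pR+R_{\geq1}$. By Lazard elimination
(\cite[Theorem~0.6]{Reutenauer}), the ideal generated by the letters in the free
Lie algebra on $V$ and the letters is the free Lie algebra on $\bigoplus_xRx$,
where each $Rx$ is isomorphic to $R$. In particular
$L_x=Rx\cong R/R_{\geq c}$ for every letter $x$.

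For a state $A$, write $A_{x_1}=\fa_Ax_1$, where $\fa_A\supseteq R_{\geq c}$ is a
left ideal of $R$. If $A$ has positive cost, then $\fa_A\neq R$, because the
$L_x$ generate all components of nonzero weight. Hence $\fa_A\subseteq\fm$. We
identify $\overline V=V/pV$ with $\fm/(pR+R_{\geq2})$ and let
$$T_A\subseteq\overline V^*\cong\F_q^3$$
be the annihilator of the image of $\fa_A$ in $\overline V$. For ideals, let
$T(H_0)$ be the annihilator of the image of $H_0$ in
$\overline V=L_0/(pL_0+\gamma_2L_0)$. For subalgebras, let
$T(H_0)=\overline V^*$. The space $T(H_0)$ is $\sigma$-invariant. In either case
it equals $\overline V^*$ for exactly one $H_0$, viz.\ $pL_0+\gamma_2L_0$ for
ideals and $L_0$ for subalgebras.

\begin{lem}\label{lem:states}
A state $A$ of cost $s\geq1$ satisfies $T_A\subseteq T(H_0)$ and
$\dim T_A\leq s-1$. Every subspace $T\subseteq T(H_0)$ equals $T_A$ for exactly
one state $A=A(T)$ of cost $1+\dim T$.
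\end{lem}

\begin{proof}
For ideals, $T_A\subseteq T(H_0)$ follows from $[H_0,x_1]\subseteq A$. We have
$s\geq\len(R/\fa_A)\geq1+\dim T_A$. Equality holds throughout if and only if
$\fa_A$ is the preimage of $T_A^\perp$ in $\fm$ and all weights with
$|\alpha|\geq2$ are inactive. For $T\subseteq T(H_0)$ these prescriptions
satisfy~\eqref{equ:incl}.
\end{proof}

For states $A,B$ of positive cost, set
$$\kappa(A,B)=\sum_{j\in\Z/e}\dim(T_A\cap\sigma^jT_B).$$
Our aim is to express $\kappa$ through the $w_n$. So consider two blocks, and
call a weight \emph{mixed} if its support is $\{1,2\}$. The group $\Gamma$, of
order $e\ell^2$, acts freely on the mixed weights. Hence $n_{\{1,2\}}$ is the sum
of the numbers $\len(L_\alpha/H_\alpha)$ over representatives of their orbits.
The mixed weights with $|\alpha|=2$ form $e$ orbits, represented by
$x_1+\sigma^jx_2$ for $j\in\Z/e$.

\begin{lem}\label{lem:mixed}
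Let $\alpha$ be a mixed weight.
\begin{enumerate}
\item If $|\alpha|\geq3$, then $L_\alpha=\sum_x[L_x,L_{\alpha-x}]$, where $x$
runs through the letters for which $\alpha-x$ is a mixed weight.
\item If $\alpha=x+y$ for letters $x,y$, then $[ux,u'y]\mapsto\iota(u)u'$
induces an isomorphism $L_\alpha/[V,L_\alpha]\cong R/R_{\geq c-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
In the Lie algebra generated by the $L_x$, the sum of the mixed components is the
ideal generated by the $[L_x,L_y]$ with $x$ and $y$ in different blocks. This
gives~(1). In (2), Lazard elimination identifies $L_\alpha$ with $R\otimes R$
modulo the terms of degree at least $c-1$. Factoring out $[V,L_\alpha]$ imposes
the relations $vu\otimes u'=-u\otimes vu'$ for $v\in V$.
\end{proof}

\subsection{Ideals}
\begin{lem}\label{lem:ideals}
In the case of ideals, $w_1(A,B)\equiv e+\kappa(A,B)$ whenever $A$ has cost $2$
and $B$ has positive cost.
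\end{lem}

\begin{proof}
Exactly one orbit of mixed weights $\alpha$ is active, with
$L_\alpha/H_\alpha\cong\F_q$. By Lemma~\ref{lem:mixed}(1), we may assume that
$\alpha=x+y$ with $x=x_1$ and $y=\sigma^jx_2$. Put $\fa=\fa_A$ and
$\fb=\sigma^j\fa_B$. As $V$ acts nilpotently, \eqref{equ:incl} says that
$H_\alpha$ contains $[V,L_\alpha]$, $[\fa x,Ry]$, and $[Rx,\fb y]$. By
Lemma~\ref{lem:mixed}(2) we have to count the hyperplanes in
$$R/(pR+\iota(\fa)+\fb+R_{\geq c-1}).$$
Since $\len(R/\fa)\leq2$, we have $\fa\supseteq R_{\geq2}$. As $c\geq3$, the
displayed space has dimension $1+\dim(T_A\cap\sigma^jT_B)$. Summing over $j$
gives the result.
\end{proof}

\subsection{Subalgebras}
In this subsection $*$ is $\leq$, so that $H_0=L_0$. Here $w_1$ does not see the
relative position of $T_A$ and $T_B$, and we have to use $w_2$. We first count
subalgebras modulo $p$.

Let $\fh$ be a $\Gamma$-invariant subalgebra of $\overline L=L/pL$ which is
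graded by weight and contains $\overline L_0$. Let
$\gr\fh\subseteq\overline L$ be the graded subalgebra associated with the
filtration $\fh\cap\gamma_k\overline L$. Write $\fh'\prec\fh$ if $\fh'$ is a
subalgebra of the same kind which arises from $\fh$ by passing to hyperplanes in
the components belonging to one orbit of mixed weights. Then
$\gr\fh/\gr\fh'$ is concentrated in a single degree, which we call the
\emph{degree} of $\fh'\prec\fh$. Put $\Pi_S=\prod_k(1-t^k)^{-b_{S,k}}$, where
$b_{S,k}$ is the dimension of the part of $\overline L/\gr\fh$ of support $S$ and
degree $k$. Define numbers $g_k(\fh)$ by
\begin{multline}\label{equ:gens}
e\ell^2\sum_kg_k(\fh)t^k=\bigl(1-(3+N)t\bigr)(\Pi_{\{1\}}+\Pi_{\{2\}})\\
-\bigl(1-(3+2N)t\bigr)\Pi_{\{1\}}\Pi_{\{2\}}\Pi_{\{1,2\}}-(1-3t),
\end{multline}
and set $g(\fh)=g_1(\fh)+\dots+g_c(\fh)$.

\begin{lem}\label{lem:gens}
The mixed part of $\fh/[\fh,\fh]$ has dimension $e\ell^2g(\fh)$. Every
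$\fh'\prec\fh$ contains $[\fh,\fh]$, and the number of $\fh'\prec\fh$ of degree
$k\leq c$ is congruent to $g_k(\fh)$.
\end{lem}

\begin{proof}
The preimage of $\gr\fh$ in the free Lie algebra over $\F_q$ is free on
homogeneous generators, by the theorem of Shirshov and Witt
(\cite[Section~2.2]{Reutenauer}). By the Poincar\'e--Birkhoff--Witt theorem, the
series counting these generators by degree is
$$1-\bigl(1-(3+2N)t\bigr)\Pi_{\{1\}}\Pi_{\{2\}}\Pi_{\{1,2\}}.$$
Likewise, those with support contained in $\{i\}$ are counted by
$1-(1-(3+N)t)\Pi_{\{i\}}$, and those of weight zero by $3t$. Hence
\eqref{equ:gens} counts the generators of mixed weight.

Lift the generators of degree at most $c$ to elements of $\fh$ of the same
weights. The only relations in $\gr\fh$ say that monomials of degree greater than
$c$ vanish. We thus obtain a filtered homomorphism $\gr\fh\to\fh$. It induces the
identity on associated graded algebras, so it is a filtered isomorphism. This
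proves the first claim.

If $\fh'\prec\fh$, then $\fh'+[\fh,\fh]\neq\fh$ by nilpotency, whence
$\fh'\supseteq[\fh,\fh]$. So $\fh'$ is given by an orbit representative $\alpha$
and, up to scalars, a nonzero linear form on the span of the generators of weight
$\alpha$. Its degree is the largest degree of a generator on which the form does
not vanish. As $q\equiv1$, the number of choices of degree $k$ is congruent to
the number of generators of weight $\alpha$ and degree $k$.
\end{proof}

Given states $A$ and $B$, let $\fh(A,B)\subseteq\overline L$ be the sum of their
images and of all mixed components. Consider those $H$ counted by $w_n(A,B)$
which contain $pL_\alpha$ for all mixed $\alpha$. For these, the inclusions
\eqref{equ:incl} with a mixed target may be checked modulo~$p$. They thus
correspond to the invariant weight-graded subalgebras of codimension $e\ell^2n$
in $\fh(A,B)$ which differ from it only in mixed weights.

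Call a state \emph{shallow} if it contains $pL+\gamma_3L$, where $L$ refers to a
single block. The states $A(T)$ of Lemma~\ref{lem:states} are shallow. There is a
unique state $O$ of cost $0$ and a unique state $A(0)$ of cost $1$. Put
$$\tau(A)=w_1(A,O)+w_1(A,A(0)).$$

\begin{lem}\label{lem:test}
For $s\in\{2,3\}$ there is a constant $\tau_s$ such that a state $A$ of cost $s$
is shallow if and only if $\tau(A)\equiv\tau_s$.
\end{lem}

\begin{proof}
For $\fh=\fh(A,B)$ we have $\Pi_{\{1,2\}}=1$ and
$$\Pi_{\{1\}}=\exp(N\lambda_A),\qquad
\lambda_A=-\sum_{\delta\in D(A)}\log(1-t^\delta),$$
where the multiset $D(A)$ contains $\delta$ with multiplicity
$b_{\{1\},\delta}/N$; similarly for $B$. The right-hand side of \eqref{equ:gens}
becomes
$$N^2\bigl(t\lambda_A+t\lambda_B-(1-3t)\lambda_A\lambda_B\bigr)+O(N^3).$$
Up to degree $c$ in $t$, this is a polynomial in $N$ with $\ell$-integral
coefficients. Write $\langle f\rangle$ for the sum of the coefficients of a
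series $f$ up to degree $c$. As $N=e\ell$, Lemma~\ref{lem:gens} yields
$$w_1(A,B)\equiv g(\fh)\equiv
e\,\bigl\langle t\lambda_A+t\lambda_B-(1-3t)\lambda_A\lambda_B\bigr\rangle.$$
Now $\lambda_O=0$ and $\lambda_{A(0)}=-\log(1-t)$. Up to an additive constant,
$\tau(A)$ is therefore congruent to $e\sum_{\delta\in D(A)}\varphi(\delta)$,
where $\varphi(\delta)=\langle-\theta\log(1-t^\delta)\rangle$ and
$$\theta=2t+(1-3t)\log(1-t)
=t+\sum_{i\geq2}\Bigl(\frac3{i-1}-\frac1i\Bigr)t^i.$$
The coefficients of $t,t^2,\dots$ in $\theta$ are positive. As $c\geq3$, it
follows that $\varphi(2)>\varphi(\delta)\geq0$ for all $\delta\geq3$.

If $A$ has cost $s\geq1$, then $D(A)$ has at most $s$ elements, exactly one of
which is $1$. It has $s$ elements if and only if $A\supseteq pL$. Thus $A$ is
shallow if and only if $D(A)$ consists of $1$ and $s-1$ copies of $2$. This holds
if and only if
$$\sum_{\delta\in D(A)}\varphi(\delta)=\varphi(1)+(s-1)\varphi(2).$$
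For $s\leq3$, both sides lie in a finite set of rational numbers which depends
only on~$c$. Its elements remain distinct modulo the large prime $\ell$.
\end{proof}

\begin{lem}\label{lem:sub}
For $s,s'\in\{2,3\}$ there is a constant $C_{s,s'}$ such that
$$w_2(A,B)\equiv C_{s,s'}+\kappa(A,B)$$
for all shallow states $A$ and $B$ of costs $s$ and $s'$.
\end{lem}

\begin{proof}
We first count the $H$ which contain $pL_\alpha$ for all mixed $\alpha$, that is,
the corresponding subalgebras $\fh''$ of $\fh=\fh(A,B)$. The multisets $D(A)$ and
$D(B)$, and hence the $g_k(\fh)$, depend only on $s$ and $s'$. If $\fh'\prec\fh$
has degree $k$, then $g(\fh')$ depends only on $s$, $s'$, and $k$. By
Lemma~\ref{lem:gens}, the number of chains $\fh''\prec\fh'\prec\fh$ is thus
congruent to a constant depending only on $s$ and $s'$.

Every $\fh''$ occurs in such a chain, as $\fh''+[\fh,\fh]\neq\fh$. If it occurs
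in two, then it is the intersection of their middle terms and contains
$[\fh,\fh]$. If it contains $[\fh,\fh]$, then it occurs in $2$ or in
$q+1\equiv2$ chains, and the number of these $\fh''$ is congruent to
$\binom{g(\fh)}2$. So the total number of $\fh''$ is congruent to a constant
depending only on $s$ and $s'$.

For each of the remaining $H$, exactly one orbit of mixed weights $\alpha$ is
active, and $L_\alpha/H_\alpha\cong\fo/p^2$. As $pL_x\subseteq H$ for all letters
$x$, Lemma~\ref{lem:mixed}(1) excludes $|\alpha|\geq3$. So let $\alpha=x+y$ with
$x=x_1$ and $y=\sigma^jx_2$. By shallowness,
$$\fa:=\fa_A=p\fo\oplus U\oplus R_{\geq2},\qquad
\fb:=\sigma^j\fa_B=p\fo\oplus U'\oplus R_{\geq2},$$
where $U,U'\subseteq V$ are the preimages of $T_A^\perp$ and
$(\sigma^jT_B)^\perp$. The conditions on $H_\alpha$ are that it be $V$-invariant
and contain $[\fa x,\fb y]$. Let $\xi\in\mu_\ell$ act on the part of $L_\alpha$
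of degree $k$ by $\xi^k$. This permutes the possible $H_\alpha$, so we need only
count those which are graded by degree. For these the cyclic module
$L_\alpha/H_\alpha$ lives in one degree, and hence
$H_\alpha\supseteq[V,L_\alpha]$.

By Lemma~\ref{lem:mixed}(2) it remains to count the submodules with quotient
$\fo/p^2$ in each graded component of $R/(\iota(\fa)\fb+R_{\geq c-1})$. The
component of degree $0$ is $\fo/p^2$ and contributes $1$. The components of
degree at least $2$ are killed by $p$. As $c\geq3$, the component of degree $1$
is
$$V/p(U+U')\cong(\fo/p^2)^r\oplus(\fo/p)^{3-r},\qquad
r=\dim(T_A\cap\sigma^jT_B).$$
It contributes $(q^{2r}-q^r)q^{3-r}/(q^2-q)\equiv r$. Summing over $j$ gives
$e+\kappa(A,B)$.
\end{proof}

\subsection{Both cases together}
For $s\in\{2,3\}$, let $\Sigma_s$ be the set of all states of cost $s$ in the
case of ideals, and the set of shallow states of cost $s$ in the case of
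subalgebras.

\begin{pro}\label{pro:graphs}
Let $\mathcal G$ be a simple graph on $[m]$ whose vertices carry labels
$s_i\in\{2,3\}$, no two vertices labelled $3$ being adjacent. Then
$$\sum_{H_0}\ \sum_{A_1\in\Sigma_{s_1}}\dots\sum_{A_m\in\Sigma_{s_m}}\
\prod_{\{i,j\}\in\mathcal G}\kappa(A_i,A_j)\in\cA.$$
\end{pro}

\begin{proof}
For ideals, substitute $w_1-e$ for $\kappa$, by Lemma~\ref{lem:ideals}. For
subalgebras, let each $A_i$ run through all states of cost $s_i$, insert the
factors $1-(\tau(A_i)-\tau_{s_i})^{\ell-1}$, and substitute $w_2-C_{s_i,s_j}$ for
$\kappa$. This is justified by Lemmas~\ref{lem:test} and~\ref{lem:sub}. Now
expand. Account for each factor $w_1(A_i,O)$ or $w_1(A_i,A(0))$ by a new block of
cost $0$ or $1$. We obtain a linear combination, with constant coefficients, of
sums \eqref{equ:graph} in which all $n_S\leq3$. These lie in $\cA$ by
Proposition~\ref{pro:separate}.
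\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:univ}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:univ}}
Fix $H_0$ for the moment. By Lemma~\ref{lem:states}, the states $A\in\Sigma_2$
with $T_A\neq0$ correspond bijectively to the $\F_q$-points of the projective
space of $T(H_0)$. Call such a state \emph{rational} if its point is fixed by
$\sigma$, that is, defined over $\F_p$. Every other point has $e$ conjugates.
Hence, for $A\in\Sigma_2$,
$$\rho(A):=\sum_{B,B'\in\Sigma_2}\kappa(A,B)\kappa(B,B')\kappa(B',A)=
\begin{cases}0&\textup{if }T_A=0,\\ e^3&\textup{if $A$ is rational},\\
e^2&\textup{otherwise}.\end{cases}$$
These three values are distinct modulo $\ell$, so the indicator function of
rationality is a polynomial in $\rho$ with constant coefficients. If $A$ is
rational, then $\kappa(A,B)$ is $e$ if $T_A\subseteq T_B$ and $0$ otherwise. For
rational $A,A',A''$ it follows from Lemma~\ref{lem:states} that
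\begin{itemize}
\item the sum $\sum_{B\in\Sigma_2}\kappa(A,B)\kappa(A',B)$ is $e^2$ if $A=A'$,
and $0$ otherwise;
\item if $A\neq A'$, then
$\sum_{B\in\Sigma_3}\kappa(A,B)\kappa(A',B)\kappa(A'',B)$ is $e^3$ if the three
points are collinear, and $0$ otherwise.
\end{itemize}

Let $\Phi$ be a Boolean combination of equalities and collinearities among points
$Q_1,\dots,Q_m$. By the above, the indicator function of the tuples of rational
states satisfying $\Phi$ is a polynomial in sums of the three displayed kinds.
Expand this polynomial, using new vertices $B,B'$ for each factor of each
monomial, and sum over $H_0$ and $\Sigma_2^m$. Proposition~\ref{pro:graphs} shows
that the result lies in $\cA$. Assume that $\Phi$ requires no three of
$Q_1,\dots,Q_4$ to be collinear. Then only the unique $H_0$ with
$T(H_0)=\overline V^*$ contributes, and so
\begin{equation}\label{equ:config}
\bigl|\{(Q_1,\dots,Q_m)\in\mathbb P^2(\F_p)^m\mid\Phi\textup{ holds}\}\bigr|
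\in\cA.
\end{equation}

We now apply von Staudt's construction. After stratifying, we may assume that
$\cX$ is affine. After introducing variables for intermediate results, we may
assume that it is defined by equations $y=y'y''+y'''$ in which each symbol is a
variable, $0$, or~$1$. A unique element of $\mathrm{PGL}_3(\F_p)$ moves
$Q_1,\dots,Q_4$ to
$$(1:0:0),\quad(0:1:0),\quad(0:0:1),\quad(1:1:1).$$
Represent each variable $y$ by a point $(y:y:1)$, that is, by a point on the line
$Q_3Q_4$ and off the line $Q_1Q_2$. The constants $0$ and $1$ are represented by
$Q_3$ and $Q_4$. The point $(y:y':1)$ is the intersection of the line through
$Q_2$ and $(y:y:1)$ with the line through $Q_1$ and $(y':y':1)$. The point
$(1:y':0)$ is the intersection of $Q_1Q_2$ with the line through $Q_3$ and
$(1:y':1)$. Finally, $y=y'y''+y'''$ holds if and only if
$$(y'':y:1),\quad(0:y''':1),\quad(1:y':0)$$
are collinear. We thus obtain a condition $\Phi$, independent of $p$, for which
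the number in \eqref{equ:config} is $p^3(p^2-1)(p^3-1)\,|\cX(\F_p)|$. The factor
in front of $|\cX(\F_p)|$ is a nonzero constant, as $\eta$ has order $e\geq5$.
Hence $|\cX(\F_p)|\in\cA$, and \eqref{equ:lie} completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
We identify functions of the prime $p$ which agree at almost all primes. The
$\Q$-valued ones then form a vector space over $\Q(X)$, with $X$ acting as
multiplication by $p$. The first lemma allows us to change the number of
generators.

\begin{lem}\label{lem:interpolate}
Let $n\in\N_0$ and let $\mathcal D\subseteq\N$ be infinite. For every $d\in\N$,
the function $a^*_{p^n}(F_{c,d})$ lies in the $\Q(X)$-span of the functions
$a^*_{p^n}(F_{c,d'})$ with $d'\in\mathcal D$.
\end{lem}

\begin{proof}
By Lagrange interpolation, it suffices to show that for each $p$ the number
$a^*_{p^n}(F_{c,d})$ is a polynomial in $p^d$ whose degree is bounded
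independently of $p$. Let $P$ be a finite $p$-group of class at most $c$ with
Frattini quotient of order $p^r$. The number of epimorphisms $F_{c,d}\to P$ is
$(|P|/p^r)^d\prod_{i=0}^{r-1}(p^d-p^i)$, a polynomial in $p^d$ of degree
$\log_p|P|$. Now $a^*_{p^n}(F_{c,d})$ is a linear combination of these numbers,
with coefficients independent of $d$. For normal subgroups, $P$ runs through the
groups of order $p^n$ and class at most $c$, and we are done.

For subgroups, $P$ runs through the transitive $p$-subgroups of $\Sym(p^n)$ of
class at most $c$. Join a point stabilizer to $P$ by a subnormal series with $n$
factors of order~$p$. Lifts $g_1,\dots,g_n$ of generators of these factors
generate a transitive subgroup. Its centralizer is semiregular, so has order at
most $p^n$. The fibres of the map $\gamma_iP\to(\gamma_{i+1}P)^{n}$,
$h\mapsto([g_1,h],\dots,[g_n,h])$, into the $n$-th Cartesian power thus have at
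most $p^n$ elements. Hence $\log_p|P|\leq n+n^2+\dots+n^c$.
\end{proof}

Call a function $f$ of $p$ \emph{geometric} if it is a $\Q(X)$-linear combination
of functions $|\cV(\F_p)|$ for varieties $\cV$ over $\Q$. Call it \emph{piecewise
rational} if there are $f_1,\dots,f_r\in\Q(X)$ with
$f(p)\in\{f_1(p),\dots,f_r(p)\}$ for almost all $p$. Both kinds of functions form
$\Q(X)$-vector spaces. By \eqref{equ:denef}, each $a^*_{p^n}(G)$ is geometric. It
is piecewise rational if $\zeta_G^*(s)$ is finitely uniform.

By the trace formula (see \cite[Chapter~4]{SerreN}), for almost all $p$ the
number $|\cV(\F_p)|$ is the value at a Frobenius element of a virtual character
of $\Gal(\overline\Q/\Q)$. This character comes from continuous $\ell$-adic
representations which are unramified at almost all primes.

\begin{lem}\label{lem:artin}
Let $f$ be geometric and piecewise rational. There are a finite Galois extension
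$K/\Q$ and functions $f_g\in\Q(X)$, for $g\in\Gal(K/\Q)$, such that
$f(p)=f_g(p)$ for almost all $p$ with Frobenius element $g$, and such that
$f_{g^k}=f_g$ whenever $k$ is prime to the order of $g$.
\end{lem}

\begin{proof}
After multiplying $f$ by a nonzero polynomial in $p$, we may assume that it is
given by a virtual character $h$ as above. Let $\chi$ be the cyclotomic
character. Let $\mathbf G$ be the Zariski closure, over $\overline\Q_\ell$, of
the image of $\Gal(\overline\Q/\Q)$ under the sum of $\chi$ and the
representations involved in $h$. Its group of components is $\Gal(K/\Q)$ for some
$K$. As $\chi$ has infinite order, it maps each component onto
$\overline\Q_\ell^\times$.

Write $f_i=u_i/v_i$ with coprime $u_i,v_i\in\Q[X]$. By Chebotarev's theorem, the
regular function $\prod_i(v_i(\chi)h-u_i(\chi))$ vanishes on $\mathbf G$. So on
the component $g$ one of its factors vanishes; denote the corresponding $f_i$ by
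$f_g$. A nonzero root of $v_i$ would be a root of $u_i$, so $f_g$ is a Laurent
polynomial, say $f_g=\sum_j\psi_j(g)X^j$. Then $h=\sum_j\psi_j\chi^j$, and the
$\psi_j$ are rational-valued class functions on $\Gal(K/\Q)$.

The products $\psi\chi^j$, for $\psi$ an irreducible character of $\Gal(K/\Q)$
and $j\in\Z$, are distinct irreducible characters of $\mathbf G$. Since $h$ is a
virtual character, linear independence of characters shows that each $\psi_j$ is
a virtual character. Being rational-valued, it satisfies
$\psi_j(g^k)=\psi_j(g)$ for $k$ prime to the order of $g$.
\end{proof}

Let $E$ be an elliptic curve over $\Q$ without complex multiplication. By Serre's
theorem~\cite{Serre72}, we may choose $\ell$ so large that
$\Gal(\Q(E[\ell])/\Q)=\mathrm{GL}_2(\F_\ell)$. Apply Theorem~\ref{thm:univ} to a
model of $E$, and let $\mathcal F$ be the resulting finite set of functions
$a^*_{p^{n_i}}(F_{c,d_i})$.

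Suppose that for infinitely many $d$ all functions $a^*_{p^n}(F_{c,d})$ are
piecewise rational, as would be the case if Theorem~\ref{thm:main} were false. By
Lemma~\ref{lem:interpolate}, all $f\in\mathcal F$ are then piecewise rational.
Choose a field $K\supseteq\Q(E[\ell])$ for which the conclusion of
Lemma~\ref{lem:artin} holds for all $f\in\mathcal F$.

As $\eta$ has odd order, $\eta=b^2$ for some $b\in\F_\ell^\times$. Let
$\gamma\in\mathrm{SL}_2(\F_\ell)$ have eigenvalues of order $\ell+1$, and let
$g\in\Gal(K/\Q)$ act on $E[\ell]$ as $b\gamma$. Let $\ell^a$ be the $\ell$-part
of $[K:\Q]$. By Dirichlet's theorem there is a prime $k>[K:\Q]$ with
$$k\equiv1\pmod{(\ell-1)\ell^a},\qquad k\not\equiv\pm1\pmod{\ell+1};$$
note that the two moduli have greatest common divisor $2$. Then $g$ and $g^k$
agree on $K\cap\Q(\mu_{\ell^\infty})$. They act on $E[\ell]$ as $b\gamma$ and
$b\gamma^k$, with determinant $\eta$ and with distinct traces.

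Fix a large prime $p$ with Frobenius element $g$; it lies in $\cP$. By
Chebotarev's theorem there are arbitrarily large primes $p'$ with Frobenius
element $g^k$ which are arbitrarily close to $p$ in $\Z_\ell$. For such a $p'$
and all $f\in\mathcal F$,
$$f(p')=f_{g^k}(p')=f_g(p')\equiv f_g(p)=f(p).$$
Theorem~\ref{thm:univ} now gives $|E(\F_{p'})|\equiv|E(\F_p)|$. But these numbers
are congruent to $1+\eta-\operatorname{tr}(b\gamma^k)$ and
$1+\eta-\operatorname{tr}(b\gamma)$. This contradiction proves
Theorem~\ref{thm:main}. \qed

\begin{rem}
The proof shows that, for almost all $d$, some coefficient $a^*_{p^n}(F_{c,d})$
is not piecewise rational. Let $T$ be a map whose orbit Dirichlet series is
$\zeta^*_{F_{c,d}}(s)$ for such a $d$, and let $T_\lambda$ be one of the product
maps of~\cite{CV}. Passing from $T$ to $T\times T_\lambda$ multiplies the number
of points of period $p^n$ by a nonzero polynomial in $p$; see
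\cite[Section~3]{CV}. So the orbit Dirichlet series of $T\times T_\lambda$ is not
finitely uniform either, and \cite[Theorem~1.1]{CV} has no analogue for these
maps.
\end{rem}

\subsection{Proof of Corollary~\ref{cor:list}}
Assume that there are infinitely many such $d$. By Lemma~\ref{lem:interpolate},
all functions $a^*_{p^n}(F_{c,d})$ then lie in the $\Q(X)$-span of the
$|\cV_i(\F_p)|$. Let $K$ be the Galois extension of $\Q$ cut out by the
$\ell$-adic cyclotomic character and the representations attached to the
$\cV_i$. Choose a prime $r$ which is unramified in $K$, so that
$\sqrt r\notin K$. Apply Theorem~\ref{thm:univ} to
$\cX=\operatorname{Spec}\Z[\sqrt r]$, and fix a large $p\in\cP$. There are
arbitrarily large primes $p'$ with $(\frac r{p'})=-(\frac rp)$ whose Frobenius
elements in $\Gal(K/\Q)$ are arbitrarily close to that of $p$. Then $p'$ and
$|\cV_i(\F_{p'})|$ are close to $p$ and $|\cV_i(\F_p)|$ in $\Z_\ell$. Hence
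$|\cX(\F_{p'})|\equiv|\cX(\F_p)|$, although one of these numbers is $0$ and the
other is~$2$. \qed

\section{The special case $c=4$: reduction modulo $p-1$}\label{sec:four}
In this section we prove Theorem~\ref{thm:four}. A uniform zeta function may be
specialized at $p=1$; cf.\ \cite{Evseev} and \cite[Section~6]{CV}. We show that
for $F_{4,d}$ the primes $p\equiv1$ and $p\equiv-1\pmod3$ lead to different
specializations. Fix $d\geq5$. Now $\ell$ denotes any prime greater than $21$.

\begin{pro}\label{pro:four}
There are integers $N_+>N_-$, depending only on $d$, such that
$a^\nl_{p^{21}}(F_{4,d})\equiv N_\pm\pmod\ell$ for almost all primes $p$ with
$p\equiv1\pmod\ell$ and $p\equiv\pm1\pmod3$.
\end{pro}

This implies Theorem~\ref{thm:four}. Indeed, suppose that $f$ exists and take
$\ell>N_+-N_-$. Fix a large prime $p\equiv1\pmod{3\ell}$, and choose a large prime
$p'\equiv-1\pmod3$ sufficiently close to $p$ in $\Z_\ell$. Then
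$N_+\equiv f(p)\equiv f(p')\equiv N_-$, which is absurd.

\begin{proof}[Proof of Proposition~\ref{pro:four}]
Let $\ff=\ff_{4,d}\otimes\F_p$, with generators $x_0,\dots,x_{d-1}$, graded by
multidegree. For almost all $p$, the number $a^\nl_{p^{21}}(F_{4,d})$ is the
number of ideals of colength $21$ in the $\F_p[[t]]$-Lie algebra $\ff[[t]]$. This
follows from \eqref{equ:lie} and the transfer principle
\cite[Section~9]{CL}, by which a definable integral has the same value over
$\Z_p$ and $\F_p[[t]]$ for almost all $p$, applied to the integrals counting
ideals in \cite[Section~5]{duSG}. The group $\mu_\ell^{d+1}$ permutes these ideals
by rescaling the $x_i$ and $t$. Its fixed points correspond to the chains
$I^{(0)}\subseteq I^{(1)}\subseteq\cdots$ of multigraded ideals of $\ff$ whose
codimensions add up to~$21$, where $I^{(n)}$ is the space of coefficients
of~$t^n$.

\emph{Degrees at most three.} The nonzero components $\ff_\alpha$ of degree at
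most $3$ are lines, except for the planes $\ff_T$ indexed by the triples
$T=\{i,j,k\}$ of distinct indices. The plane $\ff_T$ is spanned by
$[x_i,[x_j,x_k]]$ and its two cyclic shifts. These three vectors are indexed by
$T$, have sum zero, and are well defined up to a common sign. So every bijection
$T\to T'$ induces a projectivity $\mathbb P(\ff_T)\to\mathbb P(\ff_{T'})$.

Fix the dimensions of all $I_\alpha^{(n)}$ of degree at most $3$, and call these
data the \emph{shape}. There are finitely many shapes. In degrees at most $3$ it
remains to choose a line $l_T\subset\ff_T$ for each $T$ at which dimension $1$
occurs. The ideal conditions in these degrees either restrict the shape or
prescribe some of the $l_T$ to be given lines defined over $\Q$.

\emph{Degree four.} For $\alpha$ of degree $4$, the chain $I_\alpha^{(n)}$ is
subject only to containing the chain
$J_\alpha^{(n)}=\sum_i[x_i,I^{(n)}_{\alpha-x_i}]$. Choose a basis of $\ff_\alpha$
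adapted to the latter, and let the basis vector $v$ first appear in
$J_\alpha^{(m_v)}$. Rescaling the basis vectors by $\mu_\ell$ shows that the
possible chains are counted, by total codimension and modulo $\ell$, by
$$\Psi_\alpha(Y)=\prod_v(1+Y+\dots+Y^{m_v}).$$
This polynomial has constant term $1$. Its coefficients can only increase when
the dimensions of the $J_\alpha^{(n)}$ decrease. Let $\mathcal K_\alpha$ be the
kernel of the surjection $\bigoplus_i\ff_{\alpha-x_i}\to\ff_\alpha$,
$(u_i)\mapsto\sum_i[x_i,u_i]$. Then
$$\dim J^{(n)}_\alpha=\sum_i\dim I^{(n)}_{\alpha-x_i}
-\dim\Bigl(\mathcal K_\alpha\cap\bigoplus_iI^{(n)}_{\alpha-x_i}\Bigr).$$

If $\alpha$ involves at most two generators, then $\Psi_\alpha$ depends only on
the shape. If it involves exactly three, forming a triple $T$, then
$\dim\mathcal K_\alpha=4-3=1$. In this case $\Psi_\alpha$ can only increase, by a
fixed amount, when $l_T$ is one particular line defined over $\Q$.

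Suppose that $\alpha$ involves four generators, forming a set $Q$. Then
$\dim\mathcal K_\alpha=8-6=2$. For $Q=\{i,j,k,l\}$, put
$u_{ij}=\sgn(ijkl)[x_j,[x_k,x_l]]\in\ff_{Q\setminus\{i\}}$. The Jacobi identity
gives
$$[x_i,u_{ij}]+[x_j,u_{ji}]=\sgn(ijkl)\,[[x_i,x_j],[x_k,x_l]]
=-[x_k,u_{kl}]-[x_l,u_{lk}].$$
So $\mathcal K_\alpha$ is spanned by the three elements
$(u_{ij},u_{ji},u_{kl},u_{lk})$, one for each way of splitting $Q$ into two
pairs. It projects isomorphically onto each of the four planes
$\ff_{Q\setminus\{i\}}$. The resulting projectivity
$\mathbb P(\ff_{\{j,k,l\}})\to\mathbb P(\ff_{\{i,k,l\}})$ is induced by the
bijection
\begin{equation}\label{equ:transport}
j\mapsto i,\qquad k\mapsto l,\qquad l\mapsto k.
\end{equation}
Say that lines in these planes \emph{agree} if they correspond to the same line
in $\mathcal K_\alpha$.

The dimension of $J^{(n)}_\alpha$ can depend on the $l_T$ only if none of the
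four spaces $I^{(n)}_T$, $T\subset Q$, is zero. It then drops by $1$ exactly when
those of them which are lines agree. The set of these lines shrinks as $n$
increases. So the distinct nontrivial agreement conditions form a chain
$E_1\Rightarrow\dots\Rightarrow E_r$. Let $\Psi_k$ be the value of $\Psi_\alpha$
when $E_k$ is the first of them to hold, and $\Psi_{r+1}$ its value when none
holds. Then
$$\Psi_\alpha=\Psi_{r+1}+\sum_{k=1}^r(\Psi_k-\Psi_{k+1})\,\mathbf 1_{E_k},$$
and all the polynomials $\Psi_k-\Psi_{k+1}$ have nonnegative coefficients.

\emph{Positivity.} Expand $\prod_\alpha\Psi_\alpha$, as in the random-cluster
expansion of Fortuin and Kasteleyn~\cite{FK}, and sum over shapes and lines. This
expresses $a^\nl_{p^{21}}(F_{4,d})$, modulo $\ell$, as a linear combination of
the numbers of solutions of certain systems of equations in the~$l_T$. The
systems and the coefficients do not depend on $\ell$ or on the large prime $p$,
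and the coefficients are nonnegative integers. Each equation says that two lines
agree, or that a line equals a given line defined over $\Q$.

The number of solutions of a system is a product over its connected components.
In a component, one line $l_T$ determines all others, and it must be fixed by the
subgroup of $\Sym(T)$ obtained by composing the bijections \eqref{equ:transport}
along cycles. If some line of the component is prescribed, then the number of
solutions is $0$ or $1$, independently of the large prime $p$. Otherwise it is
$$p+1\equiv2,\qquad2,\qquad1+\Bigl(\frac{-3}p\Bigr),\qquad\textup{or}\qquad0,$$
according as the subgroup has order $1$, $2$, $3$, or $6$. This defines integers
$N_+$ and $N_-$ with the required congruences, and $N_+\geq N_-$ term by term.

It remains to exhibit a term for which the inequality is strict. Consider the
wheel graph with hub $0$ and rim $1,2,3,4$. Take the following shape. The space
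$I^{(0)}_\alpha$ is zero for the five vertices and the eight edges of the wheel,
and is a line for the four triangles $012$, $023$, $034$, $041$. All other
$I^{(n)}_\alpha$ of degree at most $3$ are equal to $\ff_\alpha$. This shape has
codimension $17$ and prescribes no line. For each of the four unions $Q$ of two
adjacent triangles, $\Psi_\alpha=1+Y\mathbf 1_{E}$, where $E$ says that the two
lines agree. Choose the term $Y\mathbf 1_E$ for these four $\alpha$, and the term
$1$ for all others. The resulting system occurs in codimension $17+4=21$. By
\eqref{equ:transport}, transport around the cycle
$012\to023\to034\to041\to012$ acts as
$$0\mapsto2\mapsto4\mapsto0\mapsto1,\qquad
1\mapsto3\mapsto0\mapsto4\mapsto2,\qquad
2\mapsto0\mapsto3\mapsto1\mapsto0.$$
This is a permutation of order $3$. The system therefore has
$1+(\frac{-3}p)$ solutions, and $N_+>N_-$.
\end{proof}

\end{document}
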